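# The stability manifold of an abelian variety is contractible

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the space of numerical Bridgeland stability conditions on any complex abelian variety is contractible. For the lattice of a polarization, or of a product of polarizations, we identify the whole space with the universal cover of a space of Lee–Yang polynomials. This proves a conjecture of Chunyi Li for all abelian varieties, and our proof also gives it for all projective spaces.

## 1. Introduction

Let $A$ be a complex abelian variety of dimension $n$, and let $N^*(A)$ be its ring of rational cycles modulo numerical equivalence. Fix a graded subalgebra $V\subset N^*(A)$ containing an ample class. An object $F\in D^b(A)$ has a class $v(F)\in V^*$, given by
$$\gamma\longmapsto Z_\gamma(F)=\int_A\gamma\,\mathrm{ch}(F).$$
Let $\mathrm{Stab}_V(A)$ be the space of stability conditions with the support property for $v$. Their central charges have the form $Z_\gamma$ with $\gamma\in V_{\mathbb C}$. For $V=N^*(A)$ this is the full numerical stability manifold.

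### Previous results

For $n\le2$ the manifold was described by Bridgeland [Br1, Br2] and Huybrechts–Macrì–Stellari [HMS].

For $n=3$ and $V=\mathbb Q[H]$, Bayer–Macrì–Stellari [BMS] found a component (see also [MP]), and Fu–Li–Zhao [FLZ] showed that it is the whole space. Haiden–Sung [HS] found a component for $E^3$, where $E$ is an elliptic curve without complex multiplication. This confirms a conjecture of Kontsevich in dimension 3.

In arbitrary dimension, existence is due to Yucheng Liu [Liu] for products of curves and to Chunyi Li [Li2] in general. Mass–Hom bounds and full support are proved in [LLL+, Ch]. Li–Macrì–Perry–Stellari–Zhao [LMPSZ] showed that on products of curves of positive genus, a stability condition is determined by its central charge and the phase of points. They ask which central charges occur. To my knowledge, for $n\ge4$ no component had been described and connectedness was unknown.

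### New results

**Theorem 1.** *For every $A$ and $V$, the space $\mathrm{Stab}_V(A)$ is contractible. A point of it is determined by its central charge and the common phase of the skyscraper sheaves.*

Now let $A=A_1\times\dots\times A_r$ with $\dim A_j=n_j$. Let $H_j$ be the pullback of an ample class on $A_j$, and take $V=\mathbb Q[H_1,\dots,H_r]$. The map
$$\gamma\longmapsto p_\gamma(t)=\int_A\gamma\, e^{t_1H_1+\dots+t_rH_r}$$
identifies $V_{\mathbb C}$ with the polynomials of degree at most $n_j$ in each $t_j$. We view these as sections of $\mathcal O(n_1,\dots,n_r)$ on $(\mathbb P^1)^r$. Put
$$\mathbb D=\{\operatorname{Im}t\le0\}\cup\{\infty\},\qquad \mathcal U=\{p:\ p\text{ has no zero on }\mathbb D^r\}.$$

**Theorem 2.** *For this $V$, the central charge makes $\mathrm{Stab}_V(A)$ the universal cover of $\mathcal U$. If $F$ is semistable for the charge $Z_p$, then every $q\in V_{\mathbb C}$ satisfies the sharp inequality*
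$$|Z_q(F)|\le \sup_{t\in\mathbb R^r}\left|\frac{q(t)}{p(t)}\right|\cdot|Z_p(F)|.\tag{1}$$

For $r=1$ we get $\mathrm{Stab}_{\mathbb Q[H]}(A)\cong\mathbb C\times\mathrm{Sym}^n\mathbb H$, where $\mathbb H$ is the upper half-plane. Theorem 2 computes the full manifold for very general polarized abelian varieties and for products of pairwise non-isogenous elliptic curves, since there $V=N^*(A)$.

Li's conjecture [Li1, Conjecture 1.1] for a polarized variety $(X,H)$ asks for a family of stability conditions that is invariant under $\otimes\mathcal O(H)$ and maps homeomorphically onto a set of charges defined by interlacing roots. By the Hermite–Biehler theorem, that set is the part of $\mathcal U$ (with $r=1$) where $\arg Z(\mathcal O_x)\in[0,\pi)$. Li records known cases in dimension at most 3, and expects the conjecture for abelian varieties and projective spaces.

**Theorem 3.** *Li's conjecture holds for every polarized abelian variety and for every $\mathbb P^n$.*

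We do not determine the set of central charges for arbitrary $V$. Kontsevich's conjecture for $E^n$, with $n\ge4$ and no complex multiplication, is not settled here. Section 9 shows that its analogue fails for $E=\mathbb C/\mathbb Z[i]$.

### Method

Our use of $A\times\hat A$ resembles Qin's doubling [Qin]. He replaces a symplectic torus $T$ by $T\times T^\vee$. There all linear branes, Lagrangian or coisotropic, lift to Lagrangian subtori that are complex for a canonical complex structure $J$. He recovers the original theory by averaging over finite groups of translations.

If $T$ is mirror to $A$, then $(T\times T^\vee,J)$ is the abelian variety $A\times\hat A$ [GLO], which acts on $D^b(A)$ as in the work of Mukai, Orlov and Polishchuk. We use $A\times\hat A$ in three ways:

- All linear branes are equivalent to points, so they are semistable.
- Averaging over finite subgroups defines fractional twists. The key step is to prove that these vary continuously.
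- Exchanging the two halves of the double gives the support estimate in Section 6.

Mirror symmetry is not used in the proofs.

## 2. Quoted results

For $\sigma=(Z,\mathcal P)$, let $\phi^\pm(F)$ be the extreme phases of the Harder–Narasimhan (HN) factors $F_j$ of $F$. Put
$$\mu_t(F)=\sum_j|Z(F_j)|e^{t\phi(F_j)},$$
so that $\mu_0$ is the mass. A *support constant* is a number $C$ with $\|v(F)\|\le C|Z(F)|$ for all semistable $F$. All functors are derived.

**(T1)** [Br1; Bay, Theorem 1.2] The central charge map is a local homeomorphism. Suppose a quadratic form $Q$ is nonnegative on $\sigma$-semistable classes. Then any path of charges starting at $Z$, on whose kernels $Q$ is negative definite, lifts to stability conditions, and $Q$ stays nonnegative on semistable classes.

Taking $Q=C^2|Z|^2-\|v\|^2$ shows that all charges at distance less than $1/C$ from $Z$ occur, and that support constants are locally bounded. For a fixed object, stability is an open condition and semistability is closed. The mass functions of two stability conditions in one component agree up to a bounded factor.

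**(T2)** [Ik, Proposition 3.3] For a triangle $F'\to F\to F''$ and any real $t$, we have $\mu_t(F)\le\mu_t(F')+\mu_t(F'')$.

**(T3)** [Po, Corollary 2.2.2; Li2, Proposition 3.4] Let $f:Y\to X$ be a finite map of smooth projective varieties.

- (a) If a stability condition on $X$ satisfies $f_*\mathcal O_Y\otimes\mathcal P(\phi)\subset\mathcal P(\ge\phi)$ for all $\phi$, then $\{F:f_*F\in\mathcal P(\phi)\}$ and $Z\circ f_*$ define one on $Y$.
- (b) If $f$ is surjective and a stability condition on $Y$ satisfies $f^*f_*\mathcal P(\phi)\subset\mathcal P(\le\phi)$ for all $\phi$, then $\{F:f^*F\in\mathcal P(\phi)\}$ and $Z\circ f^*$ define one on $X$.

**(T4)** [LMPSZ, §2.2] If $Z=Z'$ and $\mathcal P(0,1]\subset\mathcal P'(-1,2]$, then $\sigma=\sigma'$.

**(T5)** [Po, Theorem 3.5.1; FLZ, Theorem 1.1] Every numerical stability condition on $A$ is fixed by $A\times\hat A$, and all skyscraper sheaves are stable of one phase.

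**(T6)** [Liu; LMPSZ, Theorem 4.5] On $E^n$, let $H_j$ be the pullback of a point from the $j$-th factor. The charge $\gamma=e^{-i\sum H_j}$ occurs for $V=\mathbb Q[H_1,\dots,H_n]$.

We also use an elementary fact.

**(T7)** A sheaf on a smooth projective $X$ is a direct summand of any of its locally free resolutions truncated at length $\ell\ge\dim X$, because $\mathrm{Ext}^{\ell+1}$ vanishes between sheaves.

Apply this to the diagonal of $A$, with $L$ ample. We get a fixed finite list of pairs $(j,k)$ such that every $G\in D^b(A)$ is a summand of an iterated extension of the objects $R\Gamma(G\otimes L^{-j})\otimes L^{-j}[k]$ on that list.

## 3. Fractional twists

Fix $\sigma=(Z_\gamma,\mathcal P)\in\mathrm{Stab}_V(A)$. Let $\delta_u$ multiply the degree $k$ part of $V_{\mathbb C}$ by $u^k$, and let $[m]$ be multiplication by $m$ on $A$.

The sheaf $[m]_*\mathcal O_A$ is a sum of elements of $\hat A$, and $[m]^*[m]_*F$ is a sum of translates of $F$. By (T5), both parts of (T3) apply to $[m]$. Part (a) gives a stability condition $\sigma^{[m]}$ with charge $\delta_{m^2}\gamma$. Part (b) gives one with charge $m^{2n}\delta_{1/m^2}\gamma$. Both lie in $\mathrm{Stab}_V(A)$.

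We have $F\in\mathcal P(\phi)$ exactly when $[m]^*F\in\mathcal P^{[m]}(\phi)$. So $\sigma^{[m]}$ determines $\sigma$.

For $\xi\in V^1$, write $\xi=c_1(M)/m^2$ with $M$ a line bundle. Then $\mathrm{ch}([m]_*M)=m^{2n}e^\xi$. Define $\sigma_\xi$ by the charge $e^\xi\gamma$ and the slicing
$$\mathcal P_\xi(\phi)=\{F:\ F\otimes[m]_*M\in\mathcal P(\phi)\}.$$
It lies in $\mathrm{Stab}_V(A)$: up to a positive factor in the charge, it is obtained by twisting $\sigma^{[m]}$ by $M$ and applying (T3b).

If $M'$ is numerically equivalent to $[k]^*M$, then $[mk]_*M'$ is a sum of twists of $[m]_*M$ by elements of $\hat A$. So $\sigma_\xi$ depends only on $\xi$. Similarly, $[m]_*M_1\otimes[m]_*M_2$ is a sum of such twists of $[m]_*(M_1\otimes M_2)$. Hence $(\sigma_\xi)_\eta=\sigma_{\xi+\eta}$.

**Lemma 3.1.** *Every line bundle $M$ is $\sigma$-stable, and every $[m]_*M$ is $\sigma$-semistable.*

*Proof.* The Fourier–Mukai transform followed by $\otimes M$ is an equivalence taking a skyscraper sheaf on $\hat A$ to $M$. Apply (T5) on $\hat A$. For the second claim, apply the first to $\sigma^{[m]}$. ∎

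The next statement is called the Bayer property in [Li2].

**Lemma 3.2.** *If $M$ is an effective line bundle, then $\phi^\pm(F\otimes M)\ge\phi^\pm(F)$ for all $F\neq0$.*

*Proof.* It suffices to show $\mathrm{Hom}(F\otimes M,G)=0$ for $F\in\mathcal P(\phi)$ and $G\in\mathcal P(<\phi)$.

The bundle $M$ is pulled back from an ample bundle on a quotient abelian variety $B$. Let $\mathscr P$ be the pullback of the Poincaré bundle to $A\times\hat B$. By [Mu], $M^{-1}=\mathrm{pr}_{A*}(\mathscr P\otimes W)$ for a vector bundle $W$ on $\hat B$.

The complex $K=\mathrm{pr}_{\hat B*}(F^\vee\otimes G\otimes\mathscr P)$ has fibres $R\mathrm{Hom}(F,G\otimes\alpha)$ with $\alpha\in\hat A$. By (T5) these lie in degrees $\ge1$, so $K$ does too. Hence so does $R\mathrm{Hom}(F\otimes M,G)=R\Gamma(K\otimes W)$. ∎

Write $Z(\xi F)=\int\gamma\,\xi\,\mathrm{ch}(F)$.

**Proposition 3.3.** *Let $M$ be an effective line bundle with class $\xi\in V^1$. Let $\kappa$ be the supremum of $|\operatorname{Im}(Z(\xi G)/Z(G))|$ over $\sigma$-semistable $G$. For all $F\ne0$ and all rational $s\in[0,1]$,*
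$$0\le\phi^\pm_{\sigma_{s\xi}}(F)-\phi^\pm_\sigma(F)\le\kappa s/\pi.\tag{2}$$
*Moreover, every $\sigma$-semistable $G$ satisfies*
$$\operatorname{Im}\big(Z(\xi G)/Z(G)\big)\ge0.\tag{3}$$

*Proof.* The support property makes $\kappa$ finite. Fix $F$. Write $Z_s$ for the charge of $\sigma_{s\xi}$, and $\phi^\pm(s)$, $\mu_t(s)$ for the corresponding invariants of $F$. By Lemma 3.2 applied to the $\sigma^{[m]}$, the functions $\phi^\pm(s)$ are nondecreasing.

*Step 1: each $\mu_t(s)$ is Lipschitz in $s$.* Choose $D\in|M|$. For $0\le a<m^2$ there is a triangle
$$F\otimes[m]_*M^a\to F\otimes[m]_*M^{a+1}\to F\otimes G,\qquad G=[m]_*(M^{a+1}|_D).$$
Take $L$ symmetric in (T7). By (T2),
$$\mu_t(F\otimes G)\le C_1\sum_{j,l}h^l\big(D,M^{a+1}\otimes L^{-jm^2}\big)\le C_2\,m^{2n-2}.$$
The last step is the standard bound $h^l(D,M^a\otimes L^b)=O((1+|a|+|b|)^{\dim D})$. The constants depend on $F$ and $t$, but not on $a$ or $m$. Applying (T2) to the triangle and dividing by $m^{2n}$ gives
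$$\left|\mu_t\!\left(\tfrac{a+1}{m^2}\right)-\mu_t\!\left(\tfrac a{m^2}\right)\right|\le e^{|t|}C_2\,m^{-2}.$$
Any two rationals have a common denominator $m^2$, so Step 1 follows.

*Step 2: $\phi^\pm(s)$ extend continuously to $[0,1]$.* The operators $e^{\pm s\xi}$ are bounded on $[0,1]$, so the $\sigma_{s\xi}$ have a common support constant. Classes of objects lie in a lattice. Hence there is $\epsilon>0$ with $|Z_s(G)|\ge\epsilon$ for all $s$ and all $\sigma_{s\xi}$-semistable $G$. For $t>0$ this gives
$$\epsilon\, e^{t\phi^+(s)}\le\mu_t(s)\le\mu_0(s)\,e^{t\phi^+(s)}.$$
So the functions $t^{-1}\log\mu_t(s)$ are Lipschitz, and they converge uniformly to $\phi^+(s)$ as $t\to\infty$. For $\phi^-$, let $t\to-\infty$.

*Step 3: a bound independent of $F$.* Since $\mu_0(s)$ is bounded, the HN factors of $F$ for all $\sigma_{s\xi}$ have only finitely many classes $u$. For each such $u$, let $S_u$ be the closed set of $s\in[0,1]$ where
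$$|Z_s(u)|\ge\epsilon,\qquad Z_s(u)\in\mathbb R_{>0}e^{i\pi\phi^+(s)},\qquad|\partial_s\arg Z_s(u)|\le\kappa.$$
A rational $s=a/m^2$ lies in $S_u$ for the class $u$ of the first HN factor. The last condition holds because that factor, tensored with $[m]_*M^a$, is $\sigma$-semistable. So the sets $S_u$ cover $[0,1]$.

Any sequence $s_k\to s$ has a subsequence in one $S_u$, which then contains $s$. Along it, the difference quotients of $\phi^+$ tend to $\pi^{-1}\partial_s\arg Z_s(u)$. Thus all Dini derivatives of the continuous function $\phi^+$ are bounded by $\kappa/\pi$. The same argument applies to $\phi^-$. This proves (2).

Finally, let $G$ be semistable. By (2), $\operatorname{Im}(Z_s(G)/Z(G))\ge0$ for small rational $s>0$. Differentiating at $0$ gives (3). ∎

## 4. Uniqueness

The following criterion is a version of one in [Li1]. We include a proof.

**Lemma 4.1.** *Let $X$ be smooth and projective, with $L$ very ample. Let $\sigma,\sigma'$ have the same central charge, and suppose all skyscraper sheaves are semistable of one common phase for both. Suppose $L\otimes\mathcal P(\phi)\subset\mathcal P[\phi,\phi+\frac12]$ for all $\phi$, and likewise for $\mathcal P'$. Then $\sigma=\sigma'$.*

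*Proof.* We induct on $d=\dim X$. The case $d=0$ is clear.

Let $Y\in|L|$ be smooth and let $F\in\mathcal P(\phi)$. By orthogonality, $F\otimes L^{-1}\in\mathcal P(\ge\phi-\frac12)$. So $F\otimes\mathcal O_Y\in\mathcal P(\ge\phi)$. By (T3a), $\sigma$ and $\sigma'$ induce stability conditions on $Y$, and these agree by induction. Write $F(k)=F\otimes L^k$. It follows that $F(k)\otimes\mathcal O_Y\in\mathcal P'(\ge\phi)$ for all $k\ge0$.

Let $G\in\mathcal P'(<\phi-1)$. The long exact sequence shows that the equation of $Y$ induces bijections
$$\mathrm{Hom}(F(k+1),G)\to\mathrm{Hom}(F(k),G)\qquad(k\ge0).$$
For $k\gg0$, Serre duality and Serre vanishing identify the dual map with
$$H^0(\mathcal M(k))\to H^0(\mathcal M(k+1)),\qquad\mathcal M=\mathcal H^d(G^\vee\otimes F\otimes\omega_X).$$
Its surjectivity for all large $k$ forces the support of $\mathcal M$ to miss $Y$. By Bertini, the smooth members of $|L|$ cover $X$. So $\mathcal M=0$, and therefore $\mathrm{Hom}(F,G)=0$.

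Thus $\mathcal P(\phi)\subset\mathcal P'(\ge\phi-1)$. Exchanging $\sigma$ and $\sigma'$ and using orthogonality gives $\mathcal P(\phi)\subset\mathcal P'(\le\phi+1)$. Now apply (T4). ∎

**Proof of the second assertion of Theorem 1.** Let $\sigma,\sigma'$ have the same charge and the same phase of points. Choose $L$ very ample with class $\xi\in V^1$. Since $[m]^*\xi=m^2\xi$, the constant $\kappa$ for $\sigma^{[m]}$ is at most $m^{-2}$ times that for $\sigma$, and likewise for $\sigma'$. By (2), Lemma 4.1 applies to $\sigma^{[m]}$ and $\sigma'^{[m]}$ for large $m$. Hence $\sigma=\sigma'$. ∎

## 5. The set of central charges

Let $\mathcal N\subset V_{\mathbb C}$ be the set of charges that occur. It is open and $\mathbb C^*$-invariant. Write $\gamma_0=Z_\gamma(\mathcal O_x)$ for the degree zero part of $\gamma$. By Section 4 and (T1),
$$\mathrm{Stab}_V(A)\cong\{(\gamma,\phi)\in\mathcal N\times\mathbb R:\ \gamma_0\in\mathbb R_{>0}e^{i\pi\phi}\}.\tag{4}$$
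This is a covering of $\mathcal N$. In particular, whether an object is semistable depends only on the charge.

**Proposition 5.1.** *The set $\mathcal N$ is preserved by $\delta_u$ for $u>0$. It is also preserved by multiplication by $e^{-iy\xi}$, for $y\ge0$ and $\xi\in V^1$ effective.*

*Proof.* By Section 3, $\mathcal N$ is preserved by $\delta_u$ when $u$ is a nonzero rational square. An open set preserved by a dense subgroup is preserved by the whole group.

For the second claim, let $\gamma\in\mathcal N$ have support constant $C$. Put $Z=Z_\gamma$, $Z'=Z_{\xi\gamma}$ and
$$Q=\operatorname{Im}(Z'\bar Z)+\eta\,(C^2|Z|^2-\|v\|^2),$$
where $\eta>0$ and $\eta C^2y\le1$. By (3), $Q\ge0$ on semistable classes. On the kernel of $Z-ixZ'$, with $0\le x\le y$,
$$Q=(\eta C^2x^2-x)|Z'|^2-\eta\|v\|^2,$$
which is negative definite. By (T1), $(1-iy\xi)\mathcal N\subset\mathcal N$ for every $y\ge0$.

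The classes $(1-iy\xi/k)^{-k}e^{-iy\xi}\gamma$ tend to $\gamma$, so they lie in $\mathcal N$ for large $k$. Multiplying $k$ times by $1-iy\xi/k$ gives $e^{-iy\xi}\gamma\in\mathcal N$. ∎

**Corollary 5.2.** *In the setting of Theorem 2, $\mathcal N\subset\mathcal U$.*

*Proof.* Let $p\in\mathcal N$. Lemma 3.1 and the support property give
$$|p(t)|\ge c\prod_j(1+|t_j|)^{n_j}$$
for some $c>0$ and all $t\in\mathbb Q^r$. So $p$ has no zero on $(\mathbb{RP}^1)^r$. By Proposition 5.1, the same holds for $p(t-iy)$ whenever $y\in\mathbb R^r_{\ge0}$. Hence $p$ has no zero on $\mathbb D^r$. ∎

The next lemma is proved by the kind of wall-crossing induction used in [BMS].

**Lemma 5.3 (Schwarz lemma).** *Suppose $Z_z=Z+zW$ lies in $\mathcal N$ for all $|z|\le1$. Then $|W(F)|<|Z(F)|$ for every $Z$-semistable $F$.*

*Proof.* Call $F$ *bad* if $|W(F)|\ge|Z(F)|$. Equivalently, $Z_{z_0}(F)=0$ for some $|z_0|\le1$. By compactness there is $\epsilon>0$ with $|Z_z(G)|\ge\epsilon$ whenever $|z|\le1$ and $G$ is $Z_z$-semistable.

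Suppose there are pairs $(z,F)$ with $F$ bad and $Z_z$-semistable. Let $b$ be the infimum of $|Z_z(F)|$ over such pairs, and choose one with $|Z_z(F)|<b+\epsilon$. Move $z$ along the segment to $z_0$. The number $|Z_z(F)|$ decreases, and $F$ is not semistable at $z_0$. So $F$ is strictly semistable at some point $z_1$ of the segment.

Put $\lambda(G)=W(G)/Z_{z_1}(G)$. Then $\lambda(F)$ is a convex combination of the values of $\lambda$ on the Jordan–Hölder factors of $F$ at $z_1$. Not being bad means $|\lambda|<|1-z_1\lambda|$, that is,
$$(1-|z_1|^2)|\lambda|^2+2\operatorname{Re}(z_1\lambda)<1.$$
This is a convex condition, so some factor $G$ is bad. But $|Z_{z_1}(G)|\le|Z_{z_1}(F)|-\epsilon<b$, a contradiction. ∎

## 6. Powers of an elliptic curve

Let $A=E^n$ and $V=\mathbb Q[H_1,\dots,H_n]$, as in (T6). Write $\mathcal N_n$ and $\mathcal U_n$ for the two sets of polynomials.

The coordinates $w_j=(t_j+i)/(t_j-i)$ identify $\mathbb D$ with the closed unit disc. They turn $p/\prod(t_j-i)$ into a polynomial $f(w)$. The homotopy $f(sw)$, $0\le s\le1$, shows that $\mathcal U_n$ is connected.

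**Proposition 6.1.** $\mathcal N_n=\mathcal U_n$.

*Proof.* By Corollary 5.2 we need only show $\mathcal U_n\subset\mathcal N_n$. We induct on $n$, the case $n=0$ being trivial. Write $t'=(t_1,\dots,t_{n-1})$.

*Step 1: $q(t')(t_n-i)\in\mathcal N_n$ for all $q\in\mathcal U_{n-1}$.*

The set of $q$ for which this holds is open, and it is nonempty by (T6). We bound the support constant locally uniformly on $\mathcal U_{n-1}$. By (T1), the set is then also closed.

Suppose $Z=q(t')(t_n-i)$ occurs. Let $Y=E^{n-1}\times\{0\}$, and let $\mathrm{pr}:E^n\to E^{n-1}$ be the projection. The class $v(F)$ amounts to the pair
$$a=v(F|_Y),\qquad c=v(\mathrm{pr}_*F).$$
In these terms $Z(F)=Z_q(c)-iZ_q(a)$ and $Z(H_nF)=Z_q(a)$.

Let $\Phi$ be the Fourier–Mukai transform in the last factor. It exchanges the two halves of $E\times\hat E$ and sends $(a,c)$ to $(c,-a)$. So $Z\circ\Phi=-iZ$. By uniqueness, $\Phi$ preserves semistability.

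For semistable $F$, put $u(F)=Z(H_nF)/Z(F)$. A direct computation gives $u(\Phi F)=i-u(F)$. Applying (3) to $F$ and to $\Phi F$ gives
$$0\le\operatorname{Im}u(F)\le1.$$
So $\kappa\le1$ for $\xi=H_n$.

Fix a semistable $F$, and rotate the charge so that $F\in\mathcal P(0)$. By (2),
$$F(Y)\in\mathcal P[0,\tfrac1\pi],\qquad F(-Y)\in\mathcal P[-\tfrac1\pi,0].$$
Hence $N=F\otimes\mathcal O_Y$ lies in $\mathcal P[0,1]$. Split its HN filtration into a triangle $N'\to N\to N''$, with $N'\in\mathcal P(\frac12,1]$ and $N''\in\mathcal P[0,\frac12]$. Let $K$ be the fibre of $F\to N''$. The triangles
$$N''[-1]\to K\to F,\qquad F(-Y)\to K\to N'$$
show that $K\in\mathcal P[-\frac1\pi,0]$. So $\operatorname{Re}Z(K)\ge0$, which says $\operatorname{Re}Z(N'')\le Z(F)$.

Next, $Z(N)=Z(F(Y))-Z(F)$ has real part at least $-Z(F)$. So $-\operatorname{Re}Z(N')\le2Z(F)$. Also $\operatorname{Im}Z(N)=Z(F)\operatorname{Im}u(F)\le Z(F)$. Therefore
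$$\mu_0(N)\le\operatorname{Re}Z(N'')-\operatorname{Re}Z(N')+\operatorname{Im}Z(N)\le4|Z(F)|.$$

We have also shown that $\mathcal O_Y\otimes\mathcal P(\phi)\subset\mathcal P(\ge\phi)$ for all $\phi$. So (T3a) induces a stability condition on $Y$ with charge $q$. By uniqueness, its best support constant $C(q)$ depends only on $q$. By induction and (T1), $C(q)$ is locally bounded on all of $\mathcal U_{n-1}$. We obtain
$$\|a\|\le C(q)\,\mu_0(N)\le4C(q)|Z(F)|.$$
Applying this to $\Phi F$ gives the same bound for $\|c\|$. This is the required estimate.

*Step 2: the general case.* Write $p\in\mathcal U_n$ as $p=Z+W$, with
$$Z=q_0(t')(t_n-i),\qquad W=q_1(t')(t_n+i).$$
Then $q_0+wq_1\in\mathcal U_{n-1}$ for all $|w|\le1$. So $q_0\in\mathcal U_{n-1}$, and $|q_1/q_0|<\rho$ on $\mathbb D^{n-1}$ for some $\rho<1$.

Let $\bar q_1$ be $q_1$ with conjugated coefficients. On $(\mathbb{RP}^1)^{n-1}$ we have $|\bar q_1/q_0|=|q_1/q_0|<\rho$. By the maximum principle, $|\bar q_1/q_0|<\rho$ on $\mathbb D^{n-1}$. The complex conjugate of the charge $W$ is $\bar W=\bar q_1(t')(t_n-i)$. So Step 1 gives
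$$Z+z\rho^{-1}\bar W=(q_0+z\rho^{-1}\bar q_1)(t_n-i)\in\mathcal N_n\qquad(|z|\le1).$$
By Lemma 5.3, every $Z$-semistable $F$ satisfies
$$|W(F)|=|\bar W(F)|<\rho|Z(F)|.$$

For small $\eta>0$, the form $|Z|^2-|W|^2-\eta\|v\|^2$ is therefore nonnegative on $Z$-semistable classes. It is negative definite on $\ker(Z+sW)$ for $0\le s\le1$. By (T1), $p\in\mathcal N_n$. ∎

## 7. Proofs of Theorems 2 and 3

We use the descent and restriction method of [Li2].

Let $X=\prod_l\mathbb P^{k_l}$, with hyperplane classes $h_l$. Identify a central charge on $X$ with the polynomial $p(t)=Z(e^{\sum t_lh_l})$, and define $\mathcal U$ as before. For $R>0$, let $\mathcal U^R\subset\mathcal U$ consist of those $p$ for which $p(t+iR(1,\dots,1))\in\mathcal U$.

**Proposition 7.1.** *Each $p\in\mathcal U$, together with a compatible phase of points, defines a stability condition on $X$ with full support. This family is continuous and is preserved by tensoring with line bundles. If $p\in\mathcal U^R$, then tensoring with $\mathcal O(\pm h_l)$ changes $\phi^\pm$ by at most $k_l/(\pi R)$.*

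*Proof.* Let $\wp:E\to\mathbb P^1$ be the quotient by $\pm1$. It induces finite flat maps $E^k\to\mathrm{Sym}^k\mathbb P^1=\mathbb P^k$. Let $f:\prod E^{k_l}\to X$ be their product. Then $f^*h_l$ is the sum of the classes $\eta_j=2H_j$ in the $l$-th block. We use the $\eta_j$ to write charges on $\prod E^{k_l}$ as polynomials. This rescaling does not affect Proposition 6.1.

Let $\tilde p$ be the polarization of $p$. It has degree at most one in each variable, is symmetric in each block, and restricts to $p$ on the diagonals. By the Grace–Walsh–Szegő theorem [RS, §3.4], a symmetric multi-affine polynomial has no zero on a power of a closed disc if its diagonal restriction has none on the disc. Applied to each block in the coordinates $w_j$, this gives $\tilde p\in\mathcal U$. It also gives $\tilde p\in\mathcal U^R$ when $p\in\mathcal U^R$.

Proposition 6.1 yields a stability condition $\tau$ with charge $\tilde p$ and the chosen phase. By uniqueness, $\tau$ is invariant under the signed permutations $g$ within each block.

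We claim that the structure sheaf of $T_k=E^k\times_{\mathbb P^k}E^k$ has a filtration with quotients $\mathcal O_{\Gamma_g}(-D_g)$, where $\Gamma_g$ is the graph of $g$ and $D_g\ge0$. Use coordinates $(x,y)$. The scheme $T_k$ is finite and flat over
$$S=E^k\times_{\mathbb P^k}(E\times\mathbb P^{k-1}).$$
This is the divisor in $E^k\times E$ with the $2k$ components $\{y_1=\pm x_j\}$. Call them $S_1,\dots,S_{2k}$. Then $\mathcal O_S$ has a filtration with quotients $\mathcal O_{S_a}(-\sum_{b<a}S_b)$. The preimage in $T_k$ of each $S_a\cong E^k$ is $E\times T_{k-1}$. The claim follows by induction on $k$.

By flat base change, $f^*f_*F$ is an iterated extension of objects $g^*F\otimes\mathcal O(-D_g)$. By Lemma 3.2, $f^*f_*\mathcal P(\phi)\subset\mathcal P(\le\phi)$. So $\tau$ descends to $X$ by (T3b). Full support holds because $v\circ f^*$ is injective on $K_0(X)$. Continuity and invariance under twisting follow from the same properties upstairs.

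Finally, let $\tilde p\in\mathcal U^R$. For $|z|\le R$ we have $\tilde p+z\partial_j\tilde p=\tilde p(t+ze_j)\in\mathcal U$. By Lemma 5.3, $\kappa\le1/R$ for each $\eta_j$. Now apply (2) once for each variable in the block. ∎

**Proof of Theorem 2.** Rescaling the $H_j$ changes nothing, so assume $H_j=c_1(L_j)$ with $L_j$ very ample on $A_j$. Choose finite maps $A_j\to\mathbb P^{n_j}$ pulling $\mathcal O(1)$ back to $L_j$. Choose an embedding $A\to\mathbb P^N$ by $H=\sum H_j$. Together they give a closed embedding
$$\iota:A\to X=\mathbb P^N\times\prod_j\mathbb P^{n_j},\qquad\iota^*h_0=H,\quad\iota^*h_j=H_j.$$

By (T7), $\iota_*\mathcal O_A$ is a summand of an iterated extension of $\mathcal O_X$ and finitely many objects $M[k]$, with $M$ a line bundle and $k\ge1$. By Proposition 7.1 we can fix $R$ so large that each such $M$ changes phases by at most $1$, for all charges in $\mathcal U^R$. All these stability conditions then restrict to $A$ by (T3a). The restrictions have the support property for $V$, since the class of $\iota_*F$ determines $v(F)$.

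Apply this to the charges $\int_Xe^{-2iRh_0}\beta\,\mathrm{ch}(-)$, where $\beta\in H^*(\prod\mathbb P^{n_j},\mathbb C)$ has its polynomial in $\mathcal U^R$. Pullback identifies $H^*(\prod\mathbb P^{n_j},\mathbb C)$ with $V_{\mathbb C}$, and identifies $\mathcal U^R$ with $e^{-iRH}\mathcal U$. By Grothendieck–Riemann–Roch,
$$c\cdot\mathcal U\subset\mathcal N,\qquad c=e^{-3iRH}\,\iota^*\mathrm{td}(X)^{-1}\in V_{\mathbb C}.$$

Both $\mathcal U$ and $\mathcal N$ are invariant under $\delta_u$. So $\delta_u(c)\,\mathcal U\subset\mathcal N$ for all $u>0$. As $u\to0$, we have $\delta_u(c)\to1$. Given $\gamma\in\mathcal U$, openness gives $\delta_u(c)^{-1}\gamma\in\mathcal U$ for small $u$. Hence $\gamma\in\mathcal N$. With Corollary 5.2, this proves $\mathcal N=\mathcal U$.

Dividing by $\prod(t_j-i)^{n_j}$ and using the homotopy $f(sw)$ of Section 6, we retract $\mathcal U$ onto $\mathbb C^*e^{-iH}$. So (4) is its universal cover.

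If $|q/p|<\rho$ on $(\mathbb{RP}^1)^r$, then $p+zq/\rho\in\mathcal U$ for $|z|\le1$, by the maximum principle. Lemma 5.3 now gives (1). It is sharp by Lemma 3.1. ∎

**Proof of Theorem 3.** Take the stability conditions with phase of points in $[0,1)$. For abelian varieties these come from Theorem 2 with $r=1$, and for $\mathbb P^n$ from Proposition 7.1. They map homeomorphically onto Li's set. Tensoring by $\mathcal O(H)$ preserves the family, since it preserves the phase of points. ∎

## 8. Contractibility

Let $V$ be arbitrary, and let $H=c_1(L)\in V^1$ be ample. Theorem 2 gives $\sigma\in\mathrm{Stab}_{\mathbb Q[H]}(A)$ with charge $e^{-iH}$. We check that $\sigma$ has full support, by a mass argument in the spirit of [LLL+, Ch].

The space $\mathrm{Stab}_{\mathbb Q[H]}(A)$ is connected and contains all the $\sigma_{jH}$. So $\mu_0(F\otimes L^j)\le C_j\,\mu_0(F)$ for all $F$. By (T2) and (T7), each $G\in D^b(A)$ satisfies $\mu_0(F\otimes G)\le C_G\,\mu_0(F)$. Since $\chi$ is a coordinate on the polarized lattice, every semistable $F$ satisfies
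$$|\chi(F\otimes G)|\le C\mu_0(F\otimes G)\le CC_G|Z(F)|.$$
The classes $\mathrm{ch}(G)$ span $N^*(A)$, so $\sigma$ has full support. In particular, $\mathbb C^*e^{-iH}\subset\mathcal N$ for our $V$.

For $\gamma\in\mathcal N$ and $0\le u\le1$, put
$$\gamma(u)=e^{-i(1-u)H}\,\delta_u\gamma.$$
For $u>0$ this lies in $\mathcal N$ by Proposition 5.1. For $u=0$ it equals $\gamma_0e^{-iH}$, which also lies in $\mathcal N$. The homotopy fixes $\mathbb C^*e^{-iH}$ pointwise and preserves $\gamma_0$.

By (4), the map $(\gamma,\phi)\mapsto(\gamma(u),\phi)$ is a deformation retraction of $\mathrm{Stab}_V(A)$ onto a copy of $\mathbb C$. This completes the proof of Theorem 1. ∎

## 9. A coisotropic obstruction

Let $E=\mathbb C/\mathbb Z[i]$. Real divisor classes $H_M$ on $E^n$ correspond to Hermitian matrices $M$, with $\int e^{H_M}=\det M$. Let $V$ be generated by the rational *symmetric* matrices. These are the classes that exist for every elliptic curve, and they are mirror to Lagrangian charges. Kapustin and Orlov [KO] introduced coisotropic branes to account for the remaining classes.

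For $\gamma\in V_{\mathbb C}$, put
$$f_\gamma(w)=\frac{\int\gamma\,e^{H_M}}{\det(M-i)},\qquad w=(M+i)(M-i)^{-1}.$$
Symmetric unitary matrices $w$ form the Lagrangian Grassmannian. In these coordinates, Kontsevich's domain $\mathcal U^+(n)$ [Ha] is the component of $f=1$ in the set of $\gamma$ for which $f_\gamma$ has no zero on that Grassmannian.

**Proposition 9.1.** *For this $E$ and every $n\ge4$, some $\gamma\in\mathcal U^+(n)$ does not lie in $\mathcal N$.*

*Proof.* Take $\gamma=e^{-H_S}$ with $S$ complex symmetric and close to $i$. Then $f_\gamma$ is a nonzero multiple of $\det(1+S'w)$, where $S'=(i+S)^{-1}(i-S)$ is an arbitrary small symmetric matrix. The quadratic part of this determinant is
$$\tfrac12\sum(S'_{ac}S'_{bd}-S'_{ad}S'_{bc})\,w_{ac}w_{bd}.$$
These coefficient tensors span the irreducible $\mathrm{GL}_n$-module of algebraic curvature tensors. So every such tensor gives a function of the form $f_\gamma$.

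Let $J$ be the standard $4\times4$ complex structure, extended by zero. The algebraic curvature tensor $2J_{ab}J_{cd}+J_{ac}J_{bd}-J_{ad}J_{bc}$ gives the function
$$R(w)=2\operatorname{tr}(J^TwJw^T)+\big(\operatorname{tr}J^Tw\big)^2-\operatorname{tr}\big((wJ^T)^2\big).$$
For symmetric unitary $w$ the middle term vanishes, so $|R(w)|\le12$. The path $1-sR/20$, $0\le s\le1$, shows that $f_\gamma=1-R/20$ defines a point of $\mathcal U^+(n)$.

The Hermitian matrix $M=-iJ$ is the class of a line bundle. The upper $4\times4$ block of its Cayley transform $w$ is $J$. So $R(w)=8+16-4=20$, and $Z_\gamma$ vanishes on this line bundle. By Lemma 3.1, $\gamma\notin\mathcal N$. ∎

## References

- [Bay] A. Bayer, *A short proof of the deformation property of Bridgeland stability conditions*, Math. Ann. 375 (2019).
- [BMS] A. Bayer, E. Macrì, P. Stellari, *The space of stability conditions on abelian threefolds, and on some Calabi–Yau threefolds*, Invent. Math. 206 (2016).
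- [Br1] T. Bridgeland, *Stability conditions on triangulated categories*, Ann. of Math. 166 (2007).
- [Br2] T. Bridgeland, *Stability conditions on K3 surfaces*, Duke Math. J. 141 (2008).
- [Ch] Y. Cheng, *A remark on the full support property*, arXiv:2608.14540.
- [FLZ] L. Fu, C. Li, X. Zhao, *Stability manifolds of varieties with finite Albanese morphisms*, Trans. Amer. Math. Soc. 375 (2022).
- [GLO] V. Golyshev, V. Lunts, D. Orlov, *Mirror symmetry for abelian varieties*, J. Algebraic Geom. 10 (2001).
- [Ha] F. Haiden, *An extension of the Siegel space of complex abelian varieties and conjectures on stability structures*, Manuscripta Math. 163 (2020).
- [HS] F. Haiden, B. Sung, *The stability manifold of $E\times E\times E$*, arXiv:2410.08028.
- [HMS] D. Huybrechts, E. Macrì, P. Stellari, *Stability conditions for generic K3 categories*, Compos. Math. 144 (2008).
- [Ik] A. Ikeda, *Mass growth of objects and categorical entropy*, Nagoya Math. J. 244 (2021).
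- [KO] A. Kapustin, D. Orlov, *Remarks on A-branes, mirror symmetry, and the Fukaya category*, J. Geom. Phys. 48 (2003).
- [Li1] C. Li, *A real reduction of the manifold of Bridgeland stability conditions*, arXiv:2506.21995.
- [Li2] C. Li, *A remark on stability conditions on smooth projective varieties*, arXiv:2601.22994.
- [LLL+] C. Li, Zhiyu Liu, Ziqi Liu, E. Macrì, A. Perry, P. Stellari, X. Zhao, *Stability conditions and moduli spaces on projective families*, arXiv:2607.28411.
- [LMPSZ] C. Li, E. Macrì, A. Perry, P. Stellari, X. Zhao, *Stability conditions on products of curves and Hilbert schemes of surfaces*, arXiv:2512.14207.
- [Liu] Y. Liu, *Stability conditions on product varieties*, J. Reine Angew. Math. 770 (2021).
- [MP] A. Maciocia, D. Piyaratne, *Fourier–Mukai transforms and Bridgeland stability conditions on abelian threefolds*, Algebr. Geom. 2 (2015).
- [Mu] S. Mukai, *Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves*, Nagoya Math. J. 81 (1981).
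- [Po] A. Polishchuk, *Constant families of t-structures on derived categories of coherent sheaves*, Mosc. Math. J. 7 (2007).
- [Qin] Y. Qin, *Coisotropic branes on tori and homological mirror symmetry*, arXiv:2207.10647.
- [RS] Q. I. Rahman, G. Schmeisser, *Analytic Theory of Polynomials*, Oxford University Press, 2002.
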